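\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{\textbf{Sharpness and Endpoint Rigidity of the Obukhov--Corrsin Criterion for Passive Scalars with H\"older Vector Fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a divergence-free velocity field in $L^\infty_tC^\alpha_x$ can anomalously dissipate a passive scalar that stays bounded in $L^\infty_tC^\beta_x$, uniformly in the diffusivity, if and only if $\alpha+2\beta<1$. For each $\alpha\in(0,1)$, one explicit field works for all non-constant initial data, all diffusivities and all $\beta<(1-\alpha)/2$, and it instantly regularizes $L^2$ data to $C^\beta$. On the critical line $\alpha+2\beta=1$ there is no anomalous dissipation, and every weak solution of the transport equation is renormalized. The proofs rest on two ideas:
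\begin{enumerate}[label=(\roman*)]
\item We adapt the \emph{parallelization} of Colombo and Kumar \cite{CK26}, in which nested scales advance together instead of one after another. Each scale then carries only a small fluctuation of the scalar at any time.
\item At the critical exponent, dissipation would produce a continuous martingale more regular than the law of the iterated logarithm allows. For general weak solutions, exponential renormalizations replace the martingale.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
A basic question in the theory of turbulent mixing is how regular a scalar can remain while a rough flow destroys its variance. Given a bounded divergence-free field $v$ on the torus $\T^d$, $d\ge2$, and a diffusivity $\kappa>0$, the scalar solves
\begin{equation}\tag{AD}\label{eq:AD}
\begin{cases}
\partial_t\theta^\kappa+v\cdot\nabla\theta^\kappa=\kappa\Delta\theta^\kappa,\\
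\theta^\kappa(0,\cdot)=\theta_0,
\end{cases}
\end{equation}
and satisfies the energy identity
\begin{equation}\label{eq:energy}
\mathcal D^\kappa(t):=2\kappa\int_0^t\|\nabla\theta^\kappa(s)\|_{L^2}^2\,ds=\|\theta_0\|_{L^2}^2-\|\theta^\kappa(t)\|_{L^2}^2 .
\end{equation}
One speaks of \emph{anomalous dissipation} when $\mathcal D^\kappa(t)$ does not tend to zero with $\kappa$. Its inviscid counterpart is a weak solution of
\begin{equation}\tag{T}\label{eq:T}
\partial_t\theta+\diver(v\theta)=0
\end{equation}
whose $L^2$ norm is not constant.

The scaling theory of Obukhov \cite{Obu49} and Corrsin \cite{Cor51} predicts that a velocity with H\"older exponent $\alpha\in(0,1)$ dissipates scalars with H\"older exponent
\[
\beta_*:=\frac{1-\alpha}{2}.
\]
One half of this prediction follows from the commutator estimate of Constantin, E and Titi \cite{CET94}: if $v\in L^\infty_tC^\alpha_x$ and $\theta^\kappa$ is bounded in $L^\infty_tC^\beta_x$ with $\beta>\beta_*$, then $\mathcal D^\kappa\to0$ (see \cite{Eyi96,DEIJ22}). For $\beta=\beta_*$, the same estimate only says that the flux of variance across scales is bounded. Two questions remain, as they do in Onsager's conjecture for the Euler equations. Is every exponent $\beta<\beta_*$ compatible with dissipation? And what happens at the predicted exponent itself?

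The first question was raised by Drivas, Elgindi, Iyer and Jeong \cite{DEIJ22}. Colombo, Crippa and Sorella \cite{CCS23} and Elgindi and Liss \cite{EL24} reached every $\beta<\beta_*$ with H\"older norms that are \emph{integrated in time}. Their examples activate one scale after another and dissipate at a single instant. This excludes a bound in $L^\infty_tC^\beta_x$ for any $\beta>0$, since such a bound makes the functions $\mathcal D^\kappa$ equicontinuous. Armstrong and Vicol \cite{AV25} obtained anomalous dissipation for $\alpha<1/3$ by iterated homogenization, and conjectured that their scalars have almost optimal regularity. The closest result to ours that we know of is due to Burczak, Sz\'ekelyhidi and Wu \cite{BSW26}. In that framework, they prove time-uniform bounds for $\beta<\beta_*$, when $\alpha<1/3$ and along a sequence of diffusivities. For all $\alpha<1$, Hess-Childs and Rowan \cite{HR25a,HR25b} built fields that dissipate every datum, with a time-integrated gain of Sobolev regularity. Liss, Luan and Tan \cite{LLT26} recently obtained anomalous dissipation for every non-Osgood modulus of continuity of the velocity. To our knowledge, the time-uniform problem was open for $\alpha\ge1/3$, and the endpoint $\beta=\beta_*$ was open for every $\alpha$.

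We answer both questions.

\begin{thm}\label{thm:main}
Let $d\ge2$ and $\alpha,\beta\in(0,1)$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\alpha+2\beta<1$.
\item There are a divergence-free $v\in L^\infty(0,1;C^\alpha(\T^d))$, a smooth $\theta_0$ and a sequence $\kappa_n\to0$ such that $\theta^{\kappa_n}$ is bounded in $L^\infty(0,1;C^\beta(\T^d))$ and $\liminf_n\mathcal D^{\kappa_n}(1)>0$.
\item There are a divergence-free $v\in L^\infty(0,1;C^\alpha(\T^d))$ and a weak solution $\theta\in L^\infty(0,1;C^\beta(\T^d))$ of \eqref{eq:T} whose $L^2$ norm is not constant.
\end{enumerate}
\end{thm}

Each direction holds in a stronger form. Below the threshold, one field serves for all data, diffusivities and exponents. We write $\bar\theta_0$ for the mean of $\theta_0$.

\begin{thm}\label{thm:flex}
Let $d\ge2$ and $\alpha\in(0,1)$. There is a divergence-free field $v\in C([0,\infty);C^\alpha(\T^d))$, $1$-periodic in time, with the following properties. Let $0<\beta<\beta_*$, $\beta<\gamma\le1$ and $t_0>0$. For every $\kappa>0$ and $\theta_0\in L^2(\T^d)$,
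\begin{align}
\mathcal D^\kappa(t_0)&\ge c(t_0)\,\|\theta_0-\bar\theta_0\|_{L^2}^2,\label{eq:main-diss}\\
\sup_{t\ge0}\|\theta^\kappa(t)\|_{C^\beta}&\le C(\beta,\gamma)\,\|\theta_0\|_{C^\gamma},\label{eq:main-prop}\\
\sup_{t\ge t_0}\|\theta^\kappa(t)\|_{C^\beta}&\le C(\beta,t_0)\,\|\theta_0\|_{L^2}.\label{eq:main-reg}
\end{align}
The constants are positive and independent of $\kappa$ and $\theta_0$.
\end{thm}

At the threshold, conservation holds with some room to spare.

\begin{thm}\label{thm:rigid}
Let $\alpha\in(0,1)$ and $T>0$.
\begin{enumerate}[label=(\alph*)]
\item Let $\kappa_n\to0$, let $v_n$ be divergence-free and bounded in $L^\infty(0,T;C^\alpha(\T^d))$, and let $\theta_n$ solve \eqref{eq:AD} with velocity $v_n$ and diffusivity $\kappa_n$. Suppose that the functions $\theta_n(t,\cdot)$, $t\in[0,T]$, have a common modulus of continuity $\omega$ with
\begin{equation}\label{eq:loglog}
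\omega(r)=o\Big(r^{\beta_*}\sqrt{\log\log(1/r)}\Big)\qquad\text{as }r\to0^+.
\end{equation}
Then $\kappa_n\int_0^T\|\nabla\theta_n\|_{L^2}^2\,dt\to0$.
\item Let $v\in L^\infty(0,T;C^\alpha(\T^d))$ be divergence-free, and let $\theta\in L^\infty(0,T;C^{\beta_*}(\T^d))$ be a weak solution of \eqref{eq:T}. Then $\eta(\theta)$ solves \eqref{eq:T} for every $\eta\in C^2(\R)$. In particular, $\|\theta(t)\|_{L^2}$ is constant.
\end{enumerate}
\end{thm}

Thus the Obukhov--Corrsin exponent can be approached but never attained in H\"older spaces. Part (b) also applies to active scalars. For the SQG and incompressible porous media equations, the map $\theta\mapsto v$ is bounded on $C^{1/3}$, so weak solutions in $L^\infty_tC^{1/3}_x$ conserve the $L^2$ norm. This is the endpoint of the conservation results for exponents above $1/3$ in \cite{IV15,AW19}.

The construction starts from the work of Colombo and Kumar \cite{CK26} on the Osgood criterion for the continuity equation. They overcome a barrier of serial constructions by letting nested generations of cubes advance in parallel. Building on \cite{BCK}, they also assemble their field from a family of blocks, each containing copies of later ones, with diverging ratios of scales. We use both features. Here the barrier is the one described above: a serial flow sends the whole fluctuation to a fine scale at once. We instead divide the work of each generation into many small steps, and run all finer generations after every step.

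Our implementation differs from \cite{CK26} in one respect. There the motions are superposed at the same instant, whereas here they are interleaved on nested time intervals. The scalar carries all scales at once, but the coarse velocity is switched off while the fine one acts. That fine shears act on coarse scales as an effective diffusion is the principle of \cite{AV25}. Interleaving makes the fine dynamics exactly periodic in space, so we need neither homogenization expansions nor Lagrangian coordinates, and no restriction on $\alpha$ appears.

We do not determine the optimal sub-polynomial correction to $r^{\beta_*}$, and our field is not claimed to solve a fluid equation.

Section \ref{sec:prelim} collects notation and three lemmas. Section \ref{sec:flex} contains the construction and the proof of Theorem \ref{thm:flex}. Theorems \ref{thm:main} and \ref{thm:rigid} are proved in Section \ref{sec:rigid}.

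\section{Notations and basic lemmas}\label{sec:prelim}
We recall the properties of \eqref{eq:AD} that we need in Section \ref{subsec:operators}, study a single shear in Section \ref{subsec:BB}, and prove two lemmas on increments in Section \ref{subsec:increments}.

\subsection{Solution operators}\label{subsec:operators}
We equip $\T^d=(\R/2\pi\Z)^d$ with the uniform probability measure, and write $e_k(x)=e^{\ii k\cdot x}$ for $k\in\Z^d$. The standard basis of $\R^d$ is $\mathbf e_1,\dots,\mathbf e_d$, with indices taken modulo $d$. We set $\delta_hf:=f(\cdot+h)-f$. The symbol $\|\cdot\|$ without subscript is the operator norm on $L^2$. We use two orthogonal projections: $\Pi_N$ onto the modes with $|k|_\infty\ge N$, and $Q_{k,\lambda}$ onto the modes in $k+\lambda\Z^d$.

For bounded divergence-free $v$ and $\kappa>0$, equation \eqref{eq:AD} is well posed in $C_tL^2_x\cap L^2_tH^1_x$, and solutions are continuous for positive times. The solution operator $U$ over any time interval preserves constants and means, and is a contraction on $L^2$ and on $L^\infty$. Suppose that, throughout this interval, $v$ is $2\pi/\lambda$-periodic in each space variable for some integer $\lambda\ge1$. By uniqueness, $U$ commutes with the translations in $(2\pi/\lambda)\Z^d$. Hence
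\begin{equation}\label{eq:periodic}
UQ_{k,\lambda}=Q_{k,\lambda}U\quad\forall k\in\Z^d,\qquad\quad \|\delta_hUf\|_{L^\infty}\le\|\delta_hf\|_{L^\infty}\quad\forall h\in\tfrac{2\pi}{\lambda}\Z^d.
\end{equation}

\subsection{The building block}\label{subsec:BB}
Fix a non-negative $\chi\in C_c^\infty((0,1))$ with $\int\chi=1$. The \emph{shear} with direction $j$, integer frequency $\lambda$, displacement $a$ and duration $s$ is the divergence-free field
\begin{equation}\label{eq:shear}
w(t,x):=\frac as\,\chi\Big(\frac ts\Big)\sin(\lambda x_{j+1})\,\mathbf e_j,\qquad t\in[0,s].
\end{equation}

\begin{lem}\label{lem:shear}
There are $C>0$ and $c_0\in(0,1/2]$, depending only on $d$, with the following property. Assume $\lambda a\ge1$, and let $S_t$ be the solution operator of \eqref{eq:AD} with velocity $w$ over $[0,t]$.
\begin{enumerate}[label=(\roman*)]
\item For all $\kappa>0$ and $t\in[0,s]$, we have $\|\nabla S_tf\|_{L^\infty}\le C\lambda a\|\nabla f\|_{L^\infty}$.
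\item If $\kappa s\lambda^2(\lambda a)^2\le c_0$ and $|k_j|=|k|_\infty\le\lambda$, then
\[
\|Q_{k,2\lambda}S_se_k\|_{L^2}\le\exp\big(-c_0\min\{1,a^2|k|_\infty^2\}\big).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\theta=S_tf$. Every derivative $\partial_m\theta$ with $m\ne j+1$ solves the same equation as $\theta$. The derivative $\partial_{j+1}\theta$ solves it with source $-\partial_{j+1}w_j\,\partial_j\theta$, and $\int_0^s\|\partial_{j+1}w_j\|_{L^\infty}dt=\lambda a$. The maximum principle gives (i).

For (ii), set $z:=a|k|_\infty\le\lambda a$. The inviscid solution with datum $e_k$ is $\vartheta=e^{\ii\phi}$, where
\[
\phi(t,x)=k\cdot x-k_jA(t)\sin(\lambda x_{j+1}),
\]
and $A$ increases from $0$ to $a$. Since $|k|_\infty\le\lambda z$, we have $|\nabla\phi|\le C\lambda z$ and $|\Delta\phi|\le\lambda^2z$. Thus $|\Delta\vartheta|\le C\lambda^2(z^2+z)\le C\lambda^2(\lambda a)^2\min\{1,z\}$, and Duhamel's formula yields
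\begin{equation}\label{eq:duhamel}
\|S_se_k-\vartheta(s)\|_{L^2}\le Cc_0\min\{1,z\}.
\end{equation}
The function $\cos(z\sin y)$ has only even harmonics and $\sin(z\sin y)$ has only odd ones. Therefore
\[
\|(1-Q_{k,2\lambda})\vartheta(s)\|_{L^2}^2=\frac1{2\pi}\int_0^{2\pi}\sin^2(z\sin y)\,dy\ge4c_1^2\min\{1,z^2\}
\]
for an absolute constant $c_1>0$. Indeed, this average is continuous and positive for $z>0$, is asymptotic to $z^2/2$ at zero, and tends to $1/2$ at infinity. If $Cc_0\le c_1$, then \eqref{eq:duhamel} gives $\|(1-Q_{k,2\lambda})S_se_k\|_{L^2}\ge c_1\min\{1,z\}$. As $\|S_se_k\|_{L^2}\le1$, we get $\|Q_{k,2\lambda}S_se_k\|_{L^2}^2\le1-c_1^2\min\{1,z^2\}$. It suffices to require also $c_0\le c_1^2/2$.
\end{proof}

\subsection{Increments and moduli of continuity}\label{subsec:increments}
The next lemma recovers the gradient of an almost band-limited function from its increments on a lattice.

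\begin{lem}\label{lem:sampling}
For $\lambda\ge1$, $h_j:=(2\pi/\lambda)\mathbf e_j$ and $g\in L^\infty(\T^d)$,
\[
\|\nabla g\|_{L^\infty}\le C\lambda\max_j\|\delta_{h_j}g\|_{L^\infty}+C\sum_{|k|_\infty\ge\lambda/4}|k|_\infty|\hat g(k)|,
\]
where $C$ depends only on $d$.
\end{lem}
\begin{proof}
Write $g=g_1+g_2$ with $g_2=\Pi_{\lambda/4}g$. The sum controls $\|\nabla g_2\|_{L^\infty}$, and hence also $\lambda\|\delta_{h_j}g_2\|_{L^\infty}$. Choose $\zeta\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/4,1/4]$. The function $m(\xi):=\ii\xi\,\zeta(\xi)/(e^{2\pi\ii\xi}-1)$ is smooth and compactly supported, so it is the Fourier transform of an integrable function. Since
\[
\widehat{\partial_jg_1}(k)=\lambda\,m(k_j/\lambda)\,\widehat{\delta_{h_j}g_1}(k),
\]
we obtain $\|\partial_jg_1\|_{L^\infty}\le C\lambda\|\delta_{h_j}g_1\|_{L^\infty}$, and the claim follows.
\end{proof}

The last lemma is a form of Taylor's lower bound on the variation of Brownian paths \cite{Tay72}. We include its short proof.

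\begin{lem}\label{lem:martingale}
Let $\varphi$ be non-decreasing with $\varphi(h)=o\big(\sqrt{h\log\log(1/h)}\big)$ as $h\to0^+$. If a continuous martingale $(Z_s)_{s\in[0,T]}$ almost surely satisfies $|Z_{s'}-Z_s|\le\varphi(|s'-s|)$ for all $s,s'$, then $Z_T=Z_0$ almost surely.
\end{lem}
\begin{proof}
By the Dambis--Dubins--Schwarz theorem \cite[Chapter V]{RY99}, on an enlarged probability space $Z_s-Z_0=W(\langle Z\rangle_s)$ for a Brownian motion $W$. By the law of the iterated logarithm \cite[Chapter II]{RY99} and Fubini's theorem, almost surely
\begin{equation}\label{eq:LIL}
\limsup_{h\to0^+}\frac{|W(r+h)-W(r)|}{\sqrt{2h\log\log(1/h)}}=1\qquad\text{for a.e. }r>0.
\end{equation}
For $r\in[0,\langle Z\rangle_T]$ let $\sigma(r):=\inf\{s:\langle Z\rangle_s\ge r\}$, so that $W(r)=Z_{\sigma(r)}-Z_0$. The monotone function $\sigma$ has a finite derivative almost everywhere. At such a point $r$,
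\[
|W(r+h)-W(r)|\le\varphi\big((1+\sigma'(r))h\big)
\]
for small $h$, so the upper limit in \eqref{eq:LIL} is zero. Hence $\langle Z\rangle_T=0$ almost surely.
\end{proof}

\section{Anomalous dissipation below the threshold}\label{sec:flex}
Theorem \ref{thm:flex} reduces to the following statement.

\begin{prop}\label{prop:field}
Let $d\ge2$ and $\alpha\in(0,1)$. There are a divergence-free, $1$-periodic field $v\in C([0,\infty);C^\alpha(\T^d))$, positive times $\tau_q\to0$, and constants $\rho_q<1$ and $C_q$, such that for all $\kappa>0$ and $\theta_0\in L^2$:
\begin{enumerate}[label=(\alph*)]
\item $\|\theta^\kappa(\tau_q)-\bar\theta_0\|_{L^2}\le\rho_q\|\theta_0-\bar\theta_0\|_{L^2}$;
\item $\|\theta^\kappa(\tau_q)\|_{C^1}\le C_q\|\theta_0\|_{L^2}$;
\item if $t_*$ is zero or one of the $\tau_q$, and $0<\beta<\beta_*$, $\beta<\gamma\le1$, then
\[
\sup_{t\ge t_*}\|\theta^\kappa(t)\|_{C^\beta}\le C(\beta,\gamma)\big(\|\theta^\kappa(t_*)\|_{C^\gamma}+\|\theta_0\|_{L^2}\big).
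\]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Choose $q$ with $\tau_q\le t_0$. By \eqref{eq:energy}, conservation of the mean and (a), estimate \eqref{eq:main-diss} holds with $c(t_0)=1-\rho_q^2$. Estimate \eqref{eq:main-prop} is (c) with $t_*=0$. Estimate \eqref{eq:main-reg} follows from (b) and from (c) with $t_*=\tau_q$ and $\gamma=1$.
\end{proof}

We explain the mechanism in Section \ref{subsec:overview} and define $v$ in Section \ref{subsec:construction}. The main estimate is in Section \ref{subsec:erasure}, and Proposition \ref{prop:field} is proved in Section \ref{subsec:proof-field}.

\subsection{Overview of the construction}\label{subsec:overview}
This subsection is heuristic and is not used in the proofs. We work with frequencies $\lambda_q\to\infty$. The task of generation $q$ is to remove from the scalar all frequencies of order $\lambda_{q-1}$ or higher. A shear of frequency $\lambda_q$ and displacement $a_q\ll\lambda_{q-1}^{-1}$ moves a fraction $(a_q\lambda_{q-1})^2$ of the energy at frequency $\lambda_{q-1}$ to frequency $\lambda_q$. We then call on generation $q+1$ to remove this small portion before the next shear begins. After about $M_q\approx(a_q\lambda_{q-1})^{-2}$ such steps, the task is complete.

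From one generation to the next, time scales therefore shrink by a factor $M_q$, and amplitudes by a factor $a_q\lambda_{q-1}\approx M_q^{-1/2}$. A $C^\alpha$ velocity allows $M_q\approx(\lambda_q/\lambda_{q-1})^{1-\alpha}$. The amplitude at frequency $\lambda_q$ is then about $\lambda_q^{-\beta_*}$ at all times. In a serial construction it would reach order one.

We take $\lambda_q/\lambda_{q-1}=2^q$. With this choice, both a fixed power of $\lambda_q/\lambda_{q-1}$ and the product of polynomial losses over the first $q$ generations are of size $\lambda_q^{o(1)}$. This leaves room to make the shears so short that diffusion hardly affects them, and to remove frequencies up to errors smaller than any power of $\lambda_q^{-1}$.

\subsection{Velocity field construction}\label{subsec:construction}
\paragraph{Length scales and time series.}
Let $\lambda_q:=2^{q(q+1)/2}$, so that $\lambda_q=2^q\lambda_{q-1}$. We fix an integer $q_0$, depending only on $d$ and $\alpha$, large enough for the finitely many requirements below. For $q\ge q_0$ we set
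\begin{equation}\label{eq:parameters}
\begin{gathered}
M_q:=\big\lfloor d^{-1}2^{(1-\alpha)q-10}\big\rfloor,\qquad a_q:=\frac1{\lambda_{q-1}}\Big(\frac{q^3}{M_q}\Big)^{1/2},\qquad \eps_q:=e^{-c_0q^3/32},\\
\tau_{q_0}:=1,\qquad \tau_{q+1}:=\frac{\tau_q}{8dM_q},\qquad s_q:=2^{-5q}\tau_q,
\end{gathered}
\end{equation}
with $c_0$ from Lemma \ref{lem:shear}. For $q_0$ large we have $q^3\le M_q$ and $dM_q\le2^q$, and consequently
\begin{equation}\label{eq:a-bounds}
\lambda_{q-1}a_q\le1,\qquad 1\le\lambda_qa_q\le2^q,\qquad \lambda_qa_q\le Cq^{3/2}2^{(1-\beta_*)q}.
\end{equation}
Since $8dM_q\le2^{(1-\alpha)q-7}$, we also have
\begin{equation}\label{eq:tau-bound}
\tau_q^{-1}\le2^{-7(q-q_0)}\lambda_{q-1}^{1-\alpha}.
\end{equation}

\paragraph{Flow design.}
Each interval $[n,n+1]$, $n\ge0$ an integer, is a \emph{block} of generation $q_0$. A block of generation $q$ has length $\tau_q$ and is divided, from left to right, into:
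\begin{enumerate}[label=(\arabic*)]
\item one block of generation $q+1$;
\item $dM_q$ pairs, each made of a \emph{shear interval} of generation $q$, of length $s_q$, followed by a block of generation $q+1$;
\item a final \emph{rest interval}.
\end{enumerate}
The sub-blocks occupy at most $\tau_q/4$, and so do the shear intervals. The rest interval thus has length at least $\tau_q/2$. On the $m$th shear interval of the block, we let $v$ be the time translate of \eqref{eq:shear} with direction $m$ modulo $d$ and parameters $\lambda_q,a_q,s_q$. At all times that lie in no shear interval of any generation, we set $v=0$.

The shear intervals have disjoint interiors. By \eqref{eq:a-bounds} and \eqref{eq:tau-bound}, on those of generation $q$ we have
\[
\|v(t)\|_{C^\alpha}\le C\,\frac{a_q}{s_q}\,\lambda_q^\alpha\le C\,2^{6q}\,\frac{\lambda_{q-1}^{\alpha-1}}{\tau_q}\le C\,2^{7q_0-q}.
\]
Each generation contributes a smooth field, so the sum over generations converges in $C([0,\infty);C^\alpha)$. The field $v$ is divergence-free and $1$-periodic in time.

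Three features of the design will be used. The interval $[0,\tau_q]$ is a block of generation $q$. Every shear interval of generation $q$ starts at the end of a block of generation $q+1$. Outside the shear intervals of generation less than $q$, the field is $2\pi/\lambda_q$-periodic in each space variable.

\subsection{Properties of the blocks}\label{subsec:erasure}
Fix $\kappa>0$. All blocks of generation $q$ have the same solution operator $B_q$, and
\begin{equation}\label{eq:recursion}
B_q=R_q\,(B_{q+1}S_{q,dM_q})\cdots(B_{q+1}S_{q,1})\,B_{q+1}.
\end{equation}
Here $S_{q,m}$ is the solution operator of the $m$th shear, and $R_q$ is the heat operator of the rest interval.

\begin{lem}\label{lem:erasure}
If $q_0$ is large enough, then for every $\kappa>0$, $q\ge q_0$ and $1\le N\le\lambda_{q-1}$,
\begin{equation}\label{eq:erasure}
\|\Pi_NB_q\|\le\exp\big(-c_0q^3N^2\lambda_{q-1}^{-2}\big)+2^{q+1}\eps_{q+1}.
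\end{equation}
Moreover,
\begin{equation}\label{eq:erasure2}
\|\Pi_{\lambda_{q-1}/4}B_q\|\le\eps_q,\qquad\quad\|\Pi_1B_q\|\le1-\lambda_q^{-2}.
\end{equation}
\end{lem}
\begin{proof}
For $q_0$ large, \eqref{eq:erasure} implies \eqref{eq:erasure2} for the same $q$. Indeed, for $N=\lambda_{q-1}/4$ the right-hand side is $\eps_q^2+2^{q+1}\eps_{q+1}$, and $\eps_{q+1}\le e^{-3c_0q^2/32}\eps_q$. For $N=1$, the first term is at most $1-2\lambda_q^{-2}$ and the second is at most $\lambda_q^{-2}$. We prove \eqref{eq:erasure} by downward induction on $q$.

\smallskip\noindent\textbf{Step 1: Diffusive generations.}
Suppose that $\kappa\tau_q\ge q^3\lambda_{q-1}^{-2}$. Then \eqref{eq:erasure} follows from
\[
\|\Pi_NB_q\|\le\|\Pi_NR_q\|\le e^{-\kappa\tau_qN^2/2}
\]
and $c_0\le1/2$. By \eqref{eq:tau-bound}, $\tau_q\lambda_{q-1}^2\ge\lambda_{q-1}^{1+\alpha}$. So for our fixed $\kappa$, this case covers all sufficiently large $q$.

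\smallskip\noindent\textbf{Step 2: Reduction to Fourier multipliers.}
Suppose now that $\kappa\tau_q<q^3\lambda_{q-1}^{-2}$ and that the lemma holds for $q+1$. Set $P:=1-\Pi_{\lambda_q/4}$, so that $\|B_{q+1}-PB_{q+1}\|\le\eps_{q+1}$. We replace each of the $dM_q+1\le2^{q+1}$ factors $B_{q+1}$ in \eqref{eq:recursion} by $PB_{q+1}$. All factors are contractions, so
\begin{equation}\label{eq:replace}
\big\|B_q-R_q\,G_{dM_q}\cdots G_1\,B_{q+1}\big\|\le2^{q+1}\eps_{q+1},\qquad G_m:=PB_{q+1}S_{q,m}P.
\end{equation}
By \eqref{eq:periodic}, $B_{q+1}S_{q,m}$ preserves the span of each class $k+\lambda_q\Z^d$. The range of $P$ contains at most one mode from each class. Hence $G_m$ is a Fourier multiplier, with symbol
\[
g_m(k)=\langle B_{q+1}S_{q,m}e_k,e_k\rangle\quad\text{for }|k|_\infty<\lambda_q/4,
\]
and $g_m(k)=0$ otherwise.

\smallskip\noindent\textbf{Step 3: Bound on the symbols.}
Since $2\lambda_q$ divides $\lambda_{q+1}$, the contraction $B_{q+1}$ commutes with $Q_{k,2\lambda_q}$. Therefore
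\[
|g_m(k)|\le\|Q_{k,2\lambda_q}S_{q,m}e_k\|_{L^2}\le1 .
\]
The hypothesis of Lemma \ref{lem:shear}(ii) holds for $q_0$ large, because
\[
\kappa s_q\lambda_q^2(\lambda_qa_q)^2\le q^3\,2^{-5q}\cdot4^q\cdot4^q=q^32^{-q}\le c_0.
\]
Let $N\le|k|_\infty<\lambda_q/4$, and choose $j$ with $|k_j|=|k|_\infty$. Exactly $M_q$ of the shears have direction $j$. As $a_qN\le1$, we obtain
\[
\prod_{m=1}^{dM_q}|g_m(k)|\le\exp\big(-c_0M_qa_q^2N^2\big)=\exp\big(-c_0q^3N^2\lambda_{q-1}^{-2}\big).
\]
Since $\Pi_N$ commutes with $R_q$, this and \eqref{eq:replace} give \eqref{eq:erasure}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:field}}\label{subsec:proof-field}
We write $\theta=\theta^\kappa$. No constant below depends on $\kappa$.

\smallskip\noindent\textbf{Step 1: Dissipation and smoothing at the end of a block.}
We have $\theta(\tau_q)-\bar\theta_0=\Pi_1B_q(\theta_0-\bar\theta_0)$. So (a) follows from \eqref{eq:erasure2}, with $\rho_q=1-\lambda_q^{-2}$.

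Iterating \eqref{eq:recursion}, for every $n\ge q$ we can write $B_q=HB_nU$, where $H$ is a heat operator or the identity, and $U$ is a contraction. Hence $\|\Pi_{\lambda_{n-1}/4}B_q\|\le\eps_n$. The shell $\lambda_{n-1}/4\le|k|_\infty<\lambda_n/4$ contains at most $\lambda_n^d$ modes. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tail}
\sum_{|k|_\infty\ge\lambda_{q-1}/4}|k|_\infty\big|\widehat{B_qf}(k)\big|\le\sum_{n\ge q}\lambda_n^{1+d/2}\eps_n\|f\|_{L^2}\le C\|f\|_{L^2},
\end{equation}
with $C$ independent of $q$. Only finitely many modes remain, so (b) follows.

\smallskip\noindent\textbf{Step 2: Increments on a lattice.}
We turn to (c), and set $A:=\|\theta(t_*)\|_{C^\gamma}+\|\theta_0\|_{L^2}$, which we may assume finite and positive. Note that $t_*$ is not interior to any shear interval. Let $L_q$ be the supremum of $\|\nabla\theta(t)\|_{L^\infty}$ over all shear intervals of generation at most $q$ contained in $[t_*,\infty)$, and let $L_{q_0-1}:=0$. We claim that
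\begin{equation}\label{eq:lattice}
\|\delta_h\theta(t)\|_{L^\infty}\le A|h|^\gamma+L_{q-1}|h|\qquad\forall t\ge t_*,\quad\forall h\in\tfrac{2\pi}{\lambda_q}\Z^d,\quad\forall q\ge q_0.
\end{equation}
The closed shear intervals of generation less than $q$ contained in $[t_*,\infty)$ form a locally finite family. Let $t'$ be the last time in $[t_*,t]$ that belongs to one of them, or $t'=t_*$ if there is none. The bound holds at time $t'$ by the definitions of $A$ and $L_{q-1}$. On $(t',t)$ the field is $2\pi/\lambda_q$-periodic, so \eqref{eq:periodic} carries the bound to time $t$.

\smallskip\noindent\textbf{Step 3: Gradient bounds.}
Let $t_1\ge t_*$ be the start of a shear interval of generation $q$. Then $\theta(t_1)=B_{q+1}f$ for some $f$ with $\|f\|_{L^2}\le A$. We apply Lemma \ref{lem:sampling} with $\lambda=\lambda_q$. Using \eqref{eq:lattice} for the increments and \eqref{eq:tail} for the high modes, we get
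\[
\|\nabla\theta(t_1)\|_{L^\infty}\le C\big(A\lambda_q^{1-\gamma}+L_{q-1}\big).
\]
By Lemma \ref{lem:shear}(i) and $\lambda_qa_q\ge1$, it follows that
\[
L_q\le C\lambda_qa_q\big(A\lambda_q^{1-\gamma}+L_{q-1}\big).
\]
In particular, each $L_q$ is finite. By \eqref{eq:a-bounds}, the quantities $b_q:=L_q\lambda_q^{\beta-1}/A$ satisfy
\[
b_q\le C\,2^q\lambda_q^{\beta-\gamma}+Cq^{3/2}\,2^{-(\beta_*-\beta)q}\,b_{q-1}.
\]
Both coefficients tend to zero, since $\beta<\gamma$ and $\beta<\beta_*$. Therefore
\begin{equation}\label{eq:Lq}
L_q\le C(\beta,\gamma)\,A\,\lambda_q^{1-\beta}\qquad\forall q\ge q_0.
\end{equation}

\smallskip\noindent\textbf{Step 4: The H\"older bound.}
For $t\ge t_*$, the maximum principle gives $\|\theta(t)\|_{L^\infty}\le A$. It thus suffices to consider increments $h$ with $2\pi/\lambda_{n+1}<|h|_\infty\le2\pi/\lambda_n$ for some $n\ge q_0-1$. Rounding each coordinate towards zero on successively finer lattices, we write
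\[
h=\sum_{q>n}h_q,\qquad h_q\in\tfrac{2\pi}{\lambda_q}\Z^d,\qquad|h_q|_\infty\le\frac{2\pi}{\lambda_{q-1}},\qquad|h_{n+1}|_\infty\le|h|_\infty.
\]
By \eqref{eq:lattice} and \eqref{eq:Lq}, $\|\delta_{h_q}\theta(t)\|_{L^\infty}\le CA|h_q|^\beta$. Since $\theta(t)$ is continuous, we may sum these bounds:
\[
\|\delta_h\theta(t)\|_{L^\infty}\le CA\Big(|h|^\beta+\sum_{q\ge n+1}\lambda_q^{-\beta}\Big)\le CA|h|^\beta.
\]
This proves (c) and completes the proof of Proposition \ref{prop:field}.\qed

\section{Conservation at the threshold}\label{sec:rigid}
We first deduce the main theorem from the two others. A weak solution $\theta\in L^\infty_tC^\beta_x$ of \eqref{eq:T} is weakly continuous in time and equicontinuous in space. We always use its representative that is continuous in $(t,x)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\alpha+2\beta\ge1$, then $\beta\ge\beta_*$, and Theorem \ref{thm:rigid} excludes both (ii) and (iii). If $\alpha+2\beta<1$, then Theorem \ref{thm:flex} with any smooth non-constant datum gives (ii). For $\kappa\le1$, these solutions are bounded in $L^\infty_tC^\beta_x$, and $\partial_t\theta^\kappa$ is bounded in $L^\infty_tH^{-2}_x$. A subsequence therefore converges uniformly on $[0,1]\times\T^d$ to a weak solution $\theta\in L^\infty_tC^\beta_x$ of \eqref{eq:T}. By \eqref{eq:energy} and \eqref{eq:main-diss}, $\|\theta(1)\|_{L^2}<\|\theta_0\|_{L^2}$, which gives (iii).
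\end{proof}

It remains to prove Theorem \ref{thm:rigid}. After a short overview, we treat part (a) in Section \ref{subsec:viscous} and part (b) in Section \ref{subsec:inviscid}. A subscript $\ell$ denotes convolution in space with a standard mollifier at scale $\ell$.

\subsection{Overview of the argument}
The values of $\theta^\kappa$ along backward stochastic trajectories form a martingale whose variance is the dissipation. This is the fluctuation--dissipation relation of Drivas and Eyink \cite{DE17}. In a $C^\alpha$ field with small noise, two trajectories from the same point separate by at most about $h^{1/(1-\alpha)}$ in time $h$. If the scalar is $C^{\beta_*}$, the martingale then moves by at most $Ch^{1/2}$. Brownian motion has this scaling on average, but not along each path, and Lemma \ref{lem:martingale} turns this difference into a proof.

A general weak solution has no associated martingale, and its local dissipation may change sign. However, at the critical exponent this dissipation is a bounded function $D$, and it governs all renormalizations. Near a point where $D\neq0$, the local integral of $e^{\mu\theta}$ changes at an exponential rate of order $\mu^2$. The H\"older bound only allows a rate of order $\mu$.

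\subsection{Proof of Theorem \ref{thm:rigid}(a)}\label{subsec:viscous}
We may assume that $\omega$ is bounded, continuous and non-decreasing. After subtracting their means, the $\theta_n$ are uniformly bounded. We regard all functions as periodic functions on $\R^d$.

\smallskip\noindent\textbf{Step 1: The martingale.}
Let $X^n$ solve
\[
dX^n_s=-v_n(T-s,X^n_s)\,ds+\sqrt{2\kappa_n}\,dW_s,\qquad s\in[0,T],
\]
with $X_0^n$ uniformly distributed on $[0,2\pi)^d$. Since the drift is bounded, this equation has a weak solution, unique in law \cite{SV79}. It is a Markov process whose transition operator from time $s$ to time $s'$ is the solution operator of \eqref{eq:AD} over $[T-s',T-s]$. Hence
\[
Z^n_s:=\theta_n(T-s,X^n_s)
\]
is a bounded martingale with respect to the underlying filtration $(\mathcal F_s)$. The solution operators preserve means, so each $X_s^n$ is uniformly distributed on $\T^d$. By \eqref{eq:energy},
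\begin{equation}\label{eq:FDR}
\E(Z^n_T-Z^n_0)^2=\|\theta_n(0)\|_{L^2}^2-\|\theta_n(T)\|_{L^2}^2=2\kappa_n\int_0^T\|\nabla\theta_n\|_{L^2}^2\,dt.
\end{equation}

\smallskip\noindent\textbf{Step 2: Its increments.}
Fix $s<s'$ and set $\ell:=(s'-s)^{1/(1-\alpha)}$. Let $Y$ solve $\dot Y_r=-(v_n)_\ell(T-r,Y_r)$ on $[s,s']$, with $Y_s=X^n_s$. We have $|v_n-(v_n)_\ell|\le C\ell^\alpha$ and $|\nabla(v_n)_\ell|\le C\ell^{\alpha-1}=C/(s'-s)$. Gronwall's lemma gives
\[
|X^n_{s'}-Y_{s'}|\le C\ell+C\sqrt{\kappa_n}\,W^*,\qquad W^*:=\sup_{r\in[s,s']}|W_r-W_s|,
\]
with $C$ independent of $n,s,s'$. Thus
\[
|Z^n_{s'}-\theta_n(T-s',Y_{s'})|\le\xi_n:=\omega\big(C\ell+C\sqrt{\kappa_n}\,W^*\big).
\]
The point $Y_{s'}$ is $\mathcal F_s$-measurable, and $W^*$ is independent of $\mathcal F_s$. Taking conditional expectations gives $|Z_s^n-\theta_n(T-s',Y_{s'})|\le\E\xi_n$. Therefore
\begin{equation}\label{eq:Z-incr}
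|Z^n_{s'}-Z^n_s|\le\xi_n+\E\xi_n\longrightarrow\varphi(s'-s)\quad\text{in probability},\qquad\varphi(h):=2\,\omega\big(Ch^{1/(1-\alpha)}\big).
\end{equation}
Since $\beta_*/(1-\alpha)=1/2$, assumption \eqref{eq:loglog} gives $\varphi(h)=o\big(\sqrt{h\log\log(1/h)}\big)$.

\smallskip\noindent\textbf{Step 3: Passage to the limit.}
Let $I$ be the set of rational multiples of $T$ in $[0,T]$. Every subsequence has a further subsequence along which the uniformly bounded processes $(Z^n_s)_{s\in I}$ converge in finite-dimensional distributions. The limit $(Z_s)_{s\in I}$ is a bounded martingale in its own filtration, as one sees by testing against bounded continuous functions of finitely many past values. By \eqref{eq:Z-incr}, almost surely $|Z_{s'}-Z_s|\le\varphi(|s'-s|)$ for all $s,s'\in I$. So $Z$ extends to a continuous martingale on $[0,T]$ with the same modulus. Lemma \ref{lem:martingale} gives $Z_T=Z_0$, and hence the left-hand side of \eqref{eq:FDR} tends to zero along the subsequence. As the first subsequence was arbitrary, the proof is complete.\qed

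\subsection{Proof of Theorem \ref{thm:rigid}(b)}\label{subsec:inviscid}
In this proof $\beta:=\beta_*$, so that $2\beta=1-\alpha$.

\smallskip\noindent\textbf{Step 1: The dissipation is a bounded function.}
We argue as in \cite{CET94,DR00}. With $F_\ell:=v_\ell\theta_\ell-(v\theta)_\ell$, we have
\begin{equation}\label{eq:mollified}
\partial_t\theta_\ell+v_\ell\cdot\nabla\theta_\ell=\diver F_\ell,\qquad|F_\ell|\le C\ell^{1-\beta},\qquad|\nabla F_\ell|\le C\ell^{-\beta},\qquad|\nabla\theta_\ell|\le C\ell^{\beta-1}.
\end{equation}
To check the bounds on $F_\ell$ at a point, subtract from $v$ and $\theta$ their values at that point, which leaves $F_\ell$ unchanged, and use $\alpha+\beta=1-\beta$. For $\eta\in C^2(\R)$,
\[
\partial_t\eta(\theta_\ell)+\diver\big(v_\ell\,\eta(\theta_\ell)-\eta'(\theta_\ell)F_\ell\big)=-\eta''(\theta_\ell)\,F_\ell\cdot\nabla\theta_\ell .
\]
The functions $F_\ell\cdot\nabla\theta_\ell$ are uniformly bounded. Along a sequence $\ell\to0$ they converge weakly-$*$ to some $D\in L^\infty((0,T)\times\T^d)$. Since $\theta_\ell\to\theta$ uniformly,
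\begin{equation}\label{eq:defect}
\partial_t\eta(\theta)+\diver\big(v\,\eta(\theta)\big)=-\eta''(\theta)\,D\qquad\forall\eta\in C^2(\R).
\end{equation}
We will show that $D\ge0$ almost everywhere. Reversing time changes the signs of $v$ and $D$ and preserves the bounds in \eqref{eq:mollified}. So the same argument gives $D\le0$, and the theorem follows.

\smallskip\noindent\textbf{Step 2: Rescaling along the coarse flow.}
Fix $T'<T$. For $z=(t,x)\in(0,T')\times\T^d$ and small $\ell$, let $Y_{\ell,z}$ be the integral curve of $v_\ell$ with $Y_{\ell,z}(t)=x$. For $s\in[0,1]$ and $y\in\R^d$, define
\[
\Phi_\ell^{s,y}(z):=\big(t+\ell^{2\beta}s,\ Y_{\ell,z}(t+\ell^{2\beta}s)+\ell y\big),
\]
and, for fixed $z$,
\begin{gather*}
\tilde\theta(s,y):=\frac{\theta(\Phi^{s,y}_\ell(z))-\theta(z)}{\ell^\beta},\qquad
\tilde v(s,y):=\frac{v(\Phi^{s,y}_\ell(z))-v_\ell(\Phi^{s,0}_\ell(z))}{\ell^\alpha},\\
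\tilde D(s,y):=D(\Phi_\ell^{s,y}(z)).
\end{gather*}
By \eqref{eq:mollified}, $\theta_\ell$ varies by at most $C\ell^{2\beta}\ell^{-\beta}=C\ell^\beta$ along $Y_{\ell,z}$ in time $\ell^{2\beta}$. Together with the H\"older bounds in space, this gives
\begin{equation}\label{eq:rescaled-bounds}
|\tilde\theta(s,y)|+|\tilde v(s,y)|\le A(1+|y|),
\end{equation}
with $A$ independent of $\ell$ and $z$. For $\mu>0$, we apply \eqref{eq:defect} with $\eta(r)=\exp\big(\mu\ell^{-\beta}(r-\theta(z))\big)$. Since $\ell^{2\beta}=\ell^{1-\alpha}$, in the new variables it reads
\begin{equation}\label{eq:rescaled}
\partial_se^{\mu\tilde\theta}+\diver_y\big(\tilde v\,e^{\mu\tilde\theta}\big)=-\mu^2\tilde D\,e^{\mu\tilde\theta}.
\end{equation}

Set $\rho:=3e^{2A}$ and $\mathcal Q:=[0,1]\times\{|y|<\rho\}$. Because $v_\ell$ is divergence-free, each map $z\mapsto\Phi_\ell^{s,y}(z)$ preserves Lebesgue measure. These maps tend to the identity as $\ell\to0$, uniformly in $z$ and in $(s,y)\in\mathcal Q$. Approximating $D$ in $L^1$ by continuous functions, we find
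\[
\int_{(0,T')\times\T^d}\int_{\mathcal Q}\big|D(\Phi^{s,y}_\ell(z))-D(z)\big|\,ds\,dy\,dz\longrightarrow0 .
\]
Hence, along a sequence $\ell\to0$ and for almost every $z$,
\begin{equation}\label{eq:lebesgue}
\|\tilde D-D(z)\|_{L^1(\mathcal Q)}\longrightarrow0 .
\end{equation}

\smallskip\noindent\textbf{Step 3: Exponential moments.}
Suppose that \eqref{eq:lebesgue} holds at a point $z$ where $D(z)=-\delta<0$. Let $\zeta$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\psi(s,y):=\zeta\big(e^{-2As}|y|\big),\qquad E(s):=\int_{\R^d}\psi(s,y)\,e^{\mu\tilde\theta(s,y)}\,dy .
\]
For $s\in[0,1]$, the function $\psi(s,\cdot)$ is supported in $\{|y|<\rho\}$. Where its derivatives do not vanish we have $|y|\ge1$, and so $|\tilde v|\le2A|y|$. It follows that $\partial_s\psi+\tilde v\cdot\nabla\psi\ge0$.

By \eqref{eq:rescaled-bounds}, $|\tilde\theta|\le K:=A(1+\rho)$ on $\mathcal Q$. Testing \eqref{eq:rescaled} with $\psi$, we see that $E$ is Lipschitz and that, for almost every $s$,
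\[
E'(s)\ge\mu^2\delta\,E(s)-\mu^2e^{\mu K}\int_{|y|<\rho}|\tilde D(s,y)+\delta|\,dy .
\]
Therefore
\[
E(1)\ge e^{\mu^2\delta}\Big(E(0)-\mu^2e^{\mu K}\|\tilde D+\delta\|_{L^1(\mathcal Q)}\Big).
\]
If $V_d$ denotes the volume of the unit ball, then $E(0)\ge V_de^{-\mu K}$ and $E(1)\le V_d\rho^de^{\mu K}$. We let $\ell\to0$ with $\mu$ fixed and use \eqref{eq:lebesgue}, obtaining
\[
e^{\mu^2\delta}\le\rho^d\,e^{2\mu K}\qquad\forall\mu>0 .
\]
This fails for large $\mu$. Thus $D\ge0$ almost everywhere in $(0,T')\times\T^d$. Since $T'<T$ was arbitrary, the proof of Theorem \ref{thm:rigid} is complete.\qed

\end{document}
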